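\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.15in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{stallings}{Stallings' Theorem (for 2--complexes)}
\newtheorem*{strebelthm}{Strebel's Theorem}
\newtheorem*{introintegral}{Corollary \ref{integral}}
\newtheorem*{intromain}{Theorem \ref{main} (special case)}
\newtheorem*{introvolume}{Theorem \ref{volume}}
\newtheorem*{introcw}{Corollary \ref{ranktwo}}
\newtheorem*{introscl}{Theorem \ref{sclfree}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\G}{\Gamma}
\newcommand{\K}{\mathcal K}
\newcommand{\scl}{\operatorname{scl}}

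\begin{document}

\title{Homology and the tail of the derived series}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Stallings, the fundamental group $G$ of a finite 2--complex with $H_2=0$ and $H_1$ torsion-free has the lower central quotients of a free group. We prove the same for the \emph{derived series}, from some finite stage onwards: for large $n$, $G^{(n)}$ is a semidirect product of a perfect group and a free group. In particular the derived series of every classical knot group stops at or before the first infinite ordinal, and the quotient by its intersection is finitely presented. From a relative version we deduce that simplicial volume is monotone under ribbon concordance whenever the smaller knot has residually solvable group, as all alternating knots do. We also show that the Cochran--Harvey embeddings of free groups preserve stable commutator length, and we prove the isometry conjecture of Calegari and Walker.
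\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Stallings \cite{St} showed that the first two homology groups of a group control its lower central series $G_1=G$, $G_{n+1}=[G_n,G]$. The case that arises for the exteriors of knots, string links and ribbon disks is the following.

\begin{stallings}
Let $Y$ be a finite connected 2--complex with $H_1(Y;\Z)\cong\Z^m$ and $H_2(Y;\Z)=0$, and let $G=\pi_1(Y)$. Then $G/G_n\cong F/F_n$ for every finite $n$, where $F$ is free of rank $m$.
\end{stallings}

The derived series is given by $G^{(0)}=G$ and $G^{(\alpha+1)}=[G^{(\alpha)},G^{(\alpha)}]$, with intersections at limit ordinals. Its \emph{length} is the least $\alpha$ for which $G^{(\alpha)}$ is perfect. We write $\omega$ for the first infinite ordinal. The basic result on the derived series of the groups above dates from 1974.

\begin{strebelthm}[\cite{Str}]
For $G$ as above, every quotient $G^{(\alpha)}/G^{(\alpha+1)}$ is torsion-free, and the length of the derived series is $0$, $1$, $2$ or a limit ordinal.
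\end{strebelthm}

Cochran and Harvey \cite{CH} later proved an injectivity theorem for arbitrary finitely presented groups. If $H_2(B;\Q)=0$ and $F\to B$ is injective on $H_1(-;\Q)$, then $F/F^{(n)}$ embeds in $B/B^{(n)}$. They point out that one cannot expect isomorphisms. A knot group has the homology of $\Z$, but its quotients $G^{(n)}/G^{(n+1)}$, the higher-order Alexander modules of \cite{C}, are all non-zero unless the Alexander polynomial is $1$. What happens at $\omega$ has remained unclear. For their torsion-free derived series, stabilization at $\omega$ is raised in \cite[Example 2.11]{CH}. For the derived series itself it does not seem to have been known, even for knot groups, whether the length can exceed $\omega$.

We show that the isomorphism statement does hold for the derived series, at all ordinals, once finitely many terms have been discarded.

\begin{introintegral}
Let $Y$ be a finite connected 2--complex with $H_1(Y;\Z)$ torsion-free and $H_2(Y;\Z)=0$, and let $G=\pi_1(Y)$. Then $G^{(\omega)}$ is perfect, and for all sufficiently large $n$ there is a free group $F$ with
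\[
G^{(n)}=G^{(\omega)}\rtimes F .
\]
Hence $G^{(n)}/G^{(n+\alpha)}\cong F/F^{(\alpha)}$ for every ordinal $\alpha$. The group $G/G^{(\omega)}$ has cohomological dimension at most $2$, and it and all its finitely generated subgroups are finitely presented.
\end{introintegral}

Thus every knot group is built from a perfect group, a free group and a solvable group, in that order. The free group usually has infinite rank. The hypothesis on $H_2$ cannot be omitted, and $n$ cannot be chosen independently of $Y$ (Remarks \ref{double} and \ref{deep}).

Our main theorem is a relative version. Write $G^{(n)}_r$ for the rational derived series. A \emph{finite relative 2--complex} is a pair $(Y,X)$ of connected CW complexes such that $Y-X$ consists of finitely many cells, all of dimension at most $2$.

\begin{intromain}
Let $(Y,X)$ be a finite relative 2--complex with $H_2(Y,X;\Q)=0$, and put $A=\pi_1(X)$ and $B=\pi_1(Y)$. For all sufficiently large $n$, the group $B^{(n)}_r/B^{(\omega)}_r$ is the free product of a free group and of conjugates of $A^{(n)}_r/A^{(\omega)}_r$, one for each coset of $A/A^{(n)}_r$ in $B/B^{(n)}_r$.
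\end{intromain}

Bounded cocycles extend from free factors and can be averaged over solvable groups. The theorem therefore has metric consequences, in whose statements the derived series hardly appears. Gordon asked whether simplicial volume is monotone under ribbon concordance \cite[Section 6]{Go}, and Agol and Ren proved this for fibered knots \cite{AR}.

\begin{introvolume}
Suppose $J\ge K$ in the ribbon concordance order and the group of $K$ is residually solvable. Then $\|S^3-J\|\ge\|S^3-K\|$. This applies whenever $K$ is alternating, positive or fibered, with no hypothesis on $J$.
\end{introvolume}

The next statement was conjectured by Calegari and Walker \cite{CW}.

\begin{introcw}
Every injective homomorphism from a free group of rank two to a free group preserves stable commutator length.
\end{introcw}

Finally, enough of the argument survives the presence of 3--cells to sharpen the embedding theorem of Cochran and Harvey. This gives genus bounds in the complement of arbitrary slice disks (Corollary \ref{genus}).

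\begin{introscl}
Let $F$ be free and let $B$ be finitely presented with $H_2(B;\Q)=0$. If $\phi\colon F\to B$ is injective on $H_1(-;\Q)$, then $\phi$ preserves stable commutator length.
\end{introscl}

The closest earlier result that we know is due to Linton \cite{Li}, who proved that for a one-relator group $G^{(\omega)}_r$ is rationally perfect and is normally generated by one element. Our method descends from the work of Kielak \cite{Ki}, Okun and Schreve \cite{OS}, Fisher \cite{Fi}, and especially Fisher and Klinge \cite{FK}. The last two authors describe the division ring of a residually (poly-$\Z$ and virtually nilpotent) group by iterated Novikov rings. They deduce that, for such a group of finite type, the vanishing of the top $L^2$--Betti number makes the cohomological dimension drop far down the residual chain. Proposition \ref{union} adapts that description to series whose factors are not finitely generated. For $G/G^{(\omega)}$, however, no finite resolution is known in advance. We get around this by splitting the boundary operator itself, using the retraction of Proposition \ref{retraction}. The passage to finite presentations follows Jaikin-Zapirain and Linton \cite{JL}.

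\section{Residual series and their division rings}\label{rings}

In this section we prove Proposition \ref{split}, on which the paper rests. Modules are left modules. Elements of free modules are rows, and matrices act on the right.

Put $G^{(0)}_r=G$, let $G^{(n+1)}_r$ be the kernel of $G^{(n)}_r\to H_1(G^{(n)}_r;\Q)$, and let $G^{(\omega)}_r=\bigcap_nG^{(n)}_r$. A group $\Lambda$ is \emph{PTFA} if it has a finite subnormal series with torsion-free abelian factors. In that case $\Q\Lambda$ is an Ore domain, and we write $\K(\Lambda)$ for its division ring of fractions \cite[Section 2]{CH}.

\begin{lem}[Strebel {\cite[Section 1]{Str}}]\label{strebel}
Let $\Lambda$ be PTFA and let $\F$ be a field. A homomorphism between free $\F\Lambda$--modules, of any ranks, is injective if it becomes injective after applying $\F\otimes_{\F\Lambda}-$.
\end{lem}

The following consequence is obtained by the argument of \cite{Str,CH}. It needs no finiteness hypothesis.

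\begin{prop}\label{inject}
Let $(Y,X)$ be a pair of connected CW complexes such that the cells of $Y-X$ have dimension at most $2$ and $H_2(Y,X;\Q)=0$. Put $A=\pi_1(X)$ and $B=\pi_1(Y)$. Then $A/A^{(j)}_r\to B/B^{(j)}_r$ is injective for all $j\le\omega$.
\end{prop}

\begin{proof}[Proof of Proposition \ref{inject}]
Assume this for a finite $j$, and put $\Lambda=B/B^{(j)}_r$. Lemma \ref{strebel} gives $H_2(Y,X;\Q\Lambda)=0$. So $H_1(X;\Q\Lambda)$ embeds in $H_1(Y;\Q\Lambda)=H_1(B^{(j)}_r;\Q)$. By the inductive hypothesis $H_1(A^{(j)}_r;\Q)$ is a summand of $H_1(X;\Q\Lambda)$. This gives the statement for $j+1$, and the case $j=\omega$ follows.
\end{proof}

\begin{defn}
A \emph{residual series} of a group $\G$ is a chain of normal subgroups $\G=\G_0\supset\G_1\supset\cdots$ with trivial intersection, such that each $V_k=\G_k/\G_{k+1}$ is torsion-free abelian.
\end{defn}

From now on subscripts on $\G$ refer to a residual series. Fix one, and fix a non-principal ultrafilter on the natural numbers. The ultraproduct $\K$ of the division rings $\K(\G/\G_j)$ is a division ring containing $\Q\G$. For a subgroup $L$ of $\G$, let $D(L)$ be the division subring of $\K$ generated by $L$. Put $D_k=D(\G_k)$ and $D=D_0$.

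Choose a representative $\tilde a\in\G_k$ of each $a\in V_k$. For $j>k$ these representatives are linearly independent over $\K(\G_{k+1}/\G_j)$, as one sees by clearing denominators. Hence they are linearly independent over $D_{k+1}$. So
\[
D_{k+1}*V_k=\bigoplus_{a\in V_k}D_{k+1}\tilde a
\]
is a crossed product of a division ring with a torsion-free abelian group. It is an Ore domain, and its division ring of fractions is $D_k$.

By an \emph{order} on $V_k$ we mean a translation-invariant total order. For each order $<$, the formal sums $\sum c_a\tilde a$ with $c_a\in D_{k+1}$ and well-ordered support form a division ring, by the theorem of Malcev and Neumann \cite{N}. This ring contains $D_{k+1}*V_k$, and hence $D_k$. Thus every $f\in D_k$ has an \emph{expansion}
\[
f=\sum_{a\in V_k}c^<_a(f)\,\tilde a .
\]
The coefficient maps $c^<_a$ are left $D_{k+1}$--linear. If $f\neq0$, its \emph{leading term} for $<$ is the non-zero term with least $a$. Write $f=x^{-1}y$ with $x,y\in D_{k+1}*V_k$. Leading terms are multiplicative, and $x$ and $y$ have finitely many terms. Therefore:
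\begin{itemize}
\item[(F1)] $f$ has only finitely many leading terms as $<$ ranges over all orders;
\item[(F2)] all expansions of $f$ are supported in one finitely generated subgroup of $V_k$, namely the subgroup generated by the supports of $x$ and $y$.
\end{itemize}

\begin{defn}
Put $T^n_n=\Q\G_n$. For $k=n-1,\dots,0$ put
\[
T^n_k=\{f\in D_k \mid c^<_a(f)\in T^n_{k+1}\text{ for every order $<$ and every }a\in V_k\}.
\]
Write $T^n=T^n_0$.
\end{defn}

So $f\in T^n$ if expanding $n$ times, with any choice of orders, leaves only elements of the group ring. Conjugation by an element of $\G$ preserves $D_k$ and $D_{k+1}$, and carries the expansion for one order to the expansion for another. A downward induction on $k$ now shows that $T^n_k$ is a subring of $D_k$, that it contains $\Q\G_k$ and $T^n_{k+1}$, that it is invariant under conjugation by $\G$, and that $T^n_k\subset T^{n+1}_k$.

\begin{prop}\label{union}
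$D=\bigcup_nT^n$.
\end{prop}

\begin{proof}[Proof of Proposition \ref{union}]
Put $T_k=\bigcup_{n\ge k}T^n_k$. It is enough to show that $T_0$ is a division ring. We begin with a criterion.
\begin{itemize}
\item[$(*)$] If $0\ne f\in T_k$ and, for every order, the leading coefficient of $f$ is a unit of $T_{k+1}$, then $f$ is a unit of $T_k$.
\end{itemize}
By (F1) there is a single $n>k$ such that $f\in T^n_k$ and all leading coefficients of $f$ are units of $T^n_{k+1}$. Fix an order, and let $\ell$ be the leading term of $f$. Then $f=\ell(1-u)$, where $u$ has positive well-ordered support and coefficients in $T^n_{k+1}$. The expansion of $f^{-1}$ is $\sum_{i\ge0}u^i\ell^{-1}$, and only finitely many products contribute to each coefficient \cite{N}. So these coefficients lie in $T^n_{k+1}$. The order was arbitrary, so $f^{-1}\in T^n_k$. This proves $(*)$.

Next let $0\neq f\in\Q\G_k$. Choose $m\ge k$ so that the elements of the support of $f$ are distinct modulo $\G_m$. If $m=k$ then $f$ is a rational multiple of a group element, and is a unit. If $m>k$ then each leading coefficient of $f$ lies in $\Q\G_{k+1}$, and the elements of its support are distinct modulo $\G_m$. By $(*)$ and induction on $m-k$, the element $f$ is a unit of $T_k$.

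Finally let $0\ne f\in T^n_k$. We have just treated the case $n=k$. If $n>k$, the leading coefficients of $f$ are non-zero elements of $T^n_{k+1}$. By $(*)$ and induction on $n-k$, the element $f$ is a unit of $T_k$.
\end{proof}

\begin{prop}\label{retraction}
For each $n$ there is a left $\Q\G_n$--linear map $\pi\colon T^n\to\Q\G$ that is the identity on $\Q\G$.
\end{prop}

\begin{proof}[Proof of Proposition \ref{retraction}]
We construct $\Q\G_n$--linear retractions $\pi_k\colon T^n_k\to\Q\G_k$ by downward induction, starting with $\pi_n=\mathrm{id}$.

Choose a positive definite inner product on $V_k\otimes\R$. For each $a\in V_k$ choose an order $<_a$ such that $v<_aw$ whenever $\langle a,v\rangle>\langle a,w\rangle$. (Ties can be broken by any fixed order.) Put $c_a=c^{<_a}_a$, so that each coefficient is read from its own expansion.

We claim that, for each $f\in D_k$, only finitely many $c_a(f)$ are non-zero. By (F1), the degrees of the leading terms of $f$ form a finite set $S\subset V_k$. If $|a|>|s|$ for all $s\in S$, then $\langle a,a\rangle>\langle a,s\rangle$, so $a<_as$ for all $s\in S$. Thus $a$ precedes the degree of the leading term for $<_a$, and $c_a(f)=0$. By (F2), $c_a(f)$ also vanishes outside a finitely generated subgroup of $V_k$. That subgroup is a lattice in its real span, so it has only finitely many elements of bounded length. This proves the claim.

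Now define
\[
\pi_k(f)=\sum_{a\in V_k}\pi_{k+1}\bigl(c_a(f)\bigr)\,\tilde a\qquad(f\in T^n_k).
\]
This map is left $\Q\G_n$--linear. If $f\in\Q\G_k$, then all expansions of $f$ are the same finite sum, with coefficients in $\Q\G_{k+1}$. Hence $\pi_k(f)=f$.
\end{proof}

\begin{ex}
Let $\G=\langle t\rangle$ and $\G_1=1$. Then $T^1=D=\Q(t)$. The map $\pi$ takes the negative powers of $t$ from the expansion at $0$ and the positive powers from the expansion at $\infty$. Up to the choice of constant term, $\pi(f)$ is the Laurent polynomial in the partial fraction decomposition of $f$.
\end{ex}

\begin{prop}\label{split}
Let $M$ be an $r\times s$ matrix over $\Q\G$. Suppose that $M\colon\Q[\G/\G_m]^r\to\Q[\G/\G_m]^s$ is injective for some $m$. Then, for all sufficiently large $n$, the map $M\colon\Q\G^r\to\Q\G^s$ is a split injection of $\Q\G_n$--modules.
\end{prop}

\begin{proof}[Proof of Proposition \ref{split}]
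Let $j\ge m$. Lemma \ref{strebel}, applied with $\Lambda=\G_m/\G_j$, shows that $M$ is injective over $\Q[\G/\G_j]$. So $M$ has rank $r$ over $\K(\G/\G_j)$. It therefore has rank $r$ over $\K$, and hence over the division subring $D$. Choose a matrix $M'$ over $D$ with $MM'=I_r$. By Proposition \ref{union}, the entries of $M'$ lie in $T^n$ for all large $n$. Apply the retraction of Proposition \ref{retraction} to each coordinate. The map $y\mapsto\pi(yM')$ is $\Q\G_n$--linear, and it sends $xM$ to $x$ for every $x\in\Q\G^r$.
\end{proof}

Two more properties of expansions will be needed. The second is a special case of a theorem of Gr\"ater \cite{Gr}.

\begin{lem}\label{expand}
\begin{enumerate}
\item If $0\neq f\in T^n$, then some left $\Q\G_n$--linear map $T^n\to\Q\G_n$ is non-zero on $f$.
\item For every subgroup $L$ of $\G$, the multiplication map $D(L)\otimes_{\Q L}\Q\G\to D$ is injective.
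\end{enumerate}
\end{lem}

\begin{proof}[Proof of Lemma \ref{expand}]
Fix an order on each $V_k$. For (1), compose $n$ coefficient maps, choosing a non-zero coefficient at each step.

For (2), expand $f\in T^n$, then expand each coefficient, and so on, $n$ times in all. The result is a formal sum $\hat f\in\Q^{\G}$, which does not change when $n$ is increased. The map $f\mapsto\hat f$ is additive and injective, and it commutes with right multiplication by $\G$. The subgroups $L\cap\G_k$ form a residual series of $L$. Its division rings are the $D(L\cap\G_k)$, and its expansions are restrictions of those for $\G$. So Proposition \ref{union}, applied to $L$, shows that $\hat f$ is supported in $L$ when $f\in D(L)$. Hence the subspaces $D(L)g$, for distinct cosets $Lg$, have disjoint supports, and their sum is direct.
\end{proof}

\section{Topological applications}\label{applications}

Here we draw consequences for knots and links from the results of Sections \ref{proofmain} and \ref{bounded}. The exterior of a knot $K$ is denoted by $X_K$.

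\begin{thm}\label{knots}
Let $G$ be the group of a knot in $S^3$. Then $G^{(\omega)}$ is perfect and is the normal closure of finitely many elements. For all large $n$, the group $G^{(n)}/G^{(\omega)}$ is free and the higher-order Alexander module $G^{(n)}/G^{(n+1)}$ is free as an abelian group. The derived series has length $1$ if the Alexander polynomial is $1$, and length exactly $\omega$ otherwise.
\end{thm}

\begin{proof}
The exterior collapses to a finite 2--complex with the homology of a circle, so Corollary \ref{integral} applies. The group $G^{(1)}$ is perfect if the Alexander polynomial is $1$. Otherwise no finite term of the derived series is perfect \cite[Corollary 4.8]{C}.
\end{proof}

Corollary \ref{integral} applies in the same way to exteriors of string links and of ribbon disks. For a link of $\mu$ components with non-zero multivariable Alexander polynomial, the exterior has $H_2(-;\Q[\Z^\mu])=0$, so Corollary \ref{rational} applies.

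\begin{cor}\label{alternating}
Suppose $K$ has a Seifert surface of genus $g$ whose complement has free fundamental group, and that the Alexander polynomial of $K$ has degree $2g$. Then some finite term of the derived series of $G=\pi_1(X_K)$ is free. In particular $G$ is residually solvable. This holds for all alternating, positive and fibered knots.
\end{cor}

\begin{proof}
Let $U$ be $X_K$ cut along the surface. It has the homotopy type of a graph, and it lifts to the infinite cyclic cover $X_\infty$. The Seifert matrix is non-singular, so $H_1(U;\Q)\cong H_1(X_\infty;\Q)$. The space $X_\infty$ has the homotopy type of a 2--complex with $H_2=0$. Free groups are residually torsion-free solvable in the strong sense that $F^{(\omega)}_r=1$. So Proposition \ref{inject}, applied to a mapping cylinder, shows that $\pi_1(U)\cap G^{(\omega)}=1$.

The surface has minimal genus, so $G$ is an HNN extension with base $\pi_1(U)$. The normal subgroup $G^{(\omega)}$ acts freely on the Bass--Serre tree, and is therefore free. By Theorem \ref{knots} it is perfect, so it is trivial, and $G^{(n)}$ is free for large $n$.

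A fiber surface satisfies the hypotheses. So does the surface given by Seifert's algorithm on a homogeneous diagram, and alternating and positive diagrams are homogeneous \cite{Cr}.
\end{proof}

Following Gordon \cite{Go}, write $J\ge K$ if there is a smooth concordance from $K$ to $J$ without local maxima. The exterior $W$ of the concordance is then obtained from $X_K\times[0,1]$ by attaching 1-- and 2--handles, and $H_*(W,X_K;\Z)=0$. Let $\|S^3-K\|$ be the simplicial volume of $(X_K,\partial X_K)$.

\begin{thm}\label{volume}
Suppose $J\ge K$ and the group of $K$ is residually solvable. Then $\|S^3-J\|\ge\|S^3-K\|$.
\end{thm}

\begin{proof}
We use three standard facts. The bounded cohomology of a connected complex is isometrically that of its fundamental group \cite{Gro}. If $Z'\subset Z$ is a connected subcomplex with amenable fundamental group, then $H^3_b(Z,Z')\to H^3_b(Z)$ is an isometric isomorphism \cite{BBF}. If $v=\|S^3-K\|$ is positive, as we may assume, then $1/v$ is the infimum of $\|\beta\|$ over the classes $\beta\in H^3_b(X_K,\partial X_K)$ that take the value $1$ on the fundamental class \cite{Gro}.

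Fix such a $\beta$, and let $\epsilon>0$. The derived and rational derived series of a knot group agree, by Strebel's Theorem. So Theorem \ref{extend} applies to $(W,X_K)$. Thus the image of $\beta$ in $H^3_b(X_K)$ extends to a class in $H^3_b(W)$ of seminorm at most $\|\beta\|+\epsilon$.

Let $Z'=T^2\times[0,1]$ be the part of $\partial W$ between $X_K$ and $X_J$. The extended class lifts to $\beta'\in H^3_b(W,Z')$, with the same seminorm. By the second fact, applied to $X_K$, the restriction of $\beta'$ to $(X_K,\partial X_K)$ is $\beta$. The fundamental classes of $X_K$ and $X_J$ are equal in $H_3(W,Z')$, so $\beta'$ takes the value $1$ on that of $X_J$. Hence $1\le(\|\beta\|+\epsilon)\,\|S^3-J\|$. Now take the infimum over $\beta$ and $\epsilon$.
\end{proof}

The last application needs no ribbon hypothesis. We write $\scl_F$ for stable commutator length in $F$.

\begin{cor}\label{genus}
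Let $U$ be a trivial link with group $F$, and let $\eta$ be a curve in its complement representing a non-trivial element $w\in[F,F]$. Suppose $U$ bounds disjoint locally flat disks in a rational homology 4--ball. If $\eta$ bounds a singular oriented surface of genus $g$ in the complement of these disks, then $g\ge\scl_F(w)+\frac12$.
\end{cor}

\begin{proof}
Let $B$ be the fundamental group of the exterior of the disks. It is finitely presented. By duality, $H_2(B;\Q)=0$ and $H_1(F;\Q)\cong H_1(B;\Q)$. The group $F$ embeds in $B$ \cite[Corollary 4.5]{CH}, so $g\ge1$. The surface then gives $\scl_B(w)\le g-\frac12$. Now apply Theorem \ref{sclfree}.
\end{proof}

For $w=[x,y]^k$ the corollary gives $g\ge(k+1)/2$. By contrast, this element is a product of two commutators in every nilpotent quotient of $F$.

\section{Proof of the Main Theorem}\label{proofmain}

We now state the main theorem in full. Its homological hypothesis is needed at only one finite level of the rational derived series.

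\begin{thm}\label{main}
Let $(Y,X)$ be a finite relative 2--complex, and put $A=\pi_1(X)$ and $B=\pi_1(Y)$. Suppose that $H_2(Y,X;\Q[B/B^{(m)}_r])=0$ for some finite $m$. Let $\G=B/B^{(\omega)}_r$ and $\G_n=B^{(n)}_r/B^{(\omega)}_r$, and let $H$ be the image of $A$ in $\G$.
\begin{enumerate}
\item $H_2(Y,X;\Q\G)=0$, and $H_1(X;\Q\G)\to H_1(Y;\Q\G)$ is an isomorphism.
\item For all sufficiently large $n$, the group $\G_n$ is the free product of a free group and the subgroups $g(H\cap\G_n)g^{-1}$, where $g$ runs over suitable representatives of the cosets in $\G/H\G_n$.
\item If $m=0$, then $H=A/A^{(\omega)}_r$ and $H\cap\G_n=A^{(n)}_r/A^{(\omega)}_r$.
\end{enumerate}
\end{thm}

\begin{proof}[Proof of Theorem \ref{main}]
Part (3) is Proposition \ref{inject}. For the other parts we may collapse a forest, and so assume that $Y-X$ has no 0--cells. The chain complex $C_*(Y,X;\Q\G)$ is then a single map $M\colon\Q\G^r\to\Q\G^s$, from degree $2$ to degree $1$. Let
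\[
E=\operatorname{coker}M=H_1(Y,X;\Q\G).
\]
The $\G_n$ form a residual series, and $M$ is injective over $\Q[\G/\G_m]$. Let $n$ be large enough for Proposition \ref{split}. Then $M$ is injective, so $H_2(Y,X;\Q\G)=0$. Moreover $E$ is a direct summand of a free $\Q\G_n$--module $\Phi$.

For $j\ge n$, consider the commutative diagram
\[
\begin{array}{ccccc}
H_1(Y;\Q\G)&\longrightarrow&E&\longrightarrow&\Phi\\
\big\downarrow&&\big\downarrow&&\big\downarrow\\
H_1(Y;\Q[\G/\G_j])&\longrightarrow&\Q\otimes_{\Q\G_j}E&\longrightarrow&\Q\otimes_{\Q\G_j}\Phi .
\end{array}
\]
Here we have identified $\Q\otimes_{\Q\G_j}E$ with $H_1(Y,X;\Q[\G/\G_j])$; both are the cokernel of $M$ over $\Q[\G/\G_j]$. The left vertical map is $H_1(B^{(\omega)}_r;\Q)\to H_1(B^{(j)}_r;\Q)$. It is zero, because $B^{(\omega)}_r\subset B^{(j+1)}_r$. On the other hand $\Phi$ is free and $\bigcap_j\G_j=1$, so each non-zero element of $\Phi$ survives under the right vertical map for large $j$. It follows that $H_1(Y;\Q\G)\to E$ is zero.

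The exact sequence of the pair now gives (1). It also identifies $E$ with the kernel of $H_0(X;\Q\G)\to H_0(Y;\Q\G)$. So, with $\Omega=\G/H$, we have an exact sequence
\begin{equation}\label{aug}
0\longrightarrow E\longrightarrow\Q\Omega\longrightarrow\Q\longrightarrow0 .
\end{equation}

To pass from modules to free products we use the following lemma.

\begin{lem}\label{tree}
Let $L$ be a torsion-free group and $\Omega$ a non-empty $L$--set. Let $E$ be the kernel of $\Q\Omega\to\Q$, and let $\lambda$ be a homomorphism from $E$ to a free $\Q L$--module. Then there are an $L$--tree with trivial edge stabilizers and an equivariant map from $\Omega$ to its vertex set, under which $u,v\in\Omega$ have distinct images whenever $\lambda(u-v)\neq0$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{tree}]
Identify the free module with the finitely supported functions $S\to\Q$, for a free $L$--set $S$. The module $\Q^S$ of all functions is the $\Q$--dual of a free module, so it is injective. Hence $\lambda$ extends to a map $\Q\Omega\to\Q^S$. Any two elements of $\Omega$ are sent to functions that are \emph{almost equal}, meaning that they differ at only finitely many points. So $\Omega$ maps into an $L$--invariant almost equality class. The Almost Stability Theorem \cite[Theorem III.8.5]{DD} says that, when $L$ acts on $S$ with finite stabilizers, every such class is the vertex set of an $L$--tree with finite edge stabilizers.
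\end{proof}

The group $\G$ is torsion-free. Apply Lemma \ref{tree} to $L=\G_n$ and the inclusion $E\subset\Phi$. We get a $\G_n$--tree with trivial edge stabilizers whose vertex set contains $\Omega$. By Bass--Serre theory, $\G_n$ is the free product of a free group and the stabilizers of suitable representatives of the vertex orbits. The orbits in $\Omega$ correspond to the cosets in $\G/H\G_n$, and the stabilizer of $gH$ is $g(H\cap\G_n)g^{-1}$.

Let $L$ be the stabilizer of a vertex outside $\Omega$. An element fixing two vertices fixes an edge, so $L$ acts freely on $\Omega$. Thus \eqref{aug} is a projective resolution of $\Q$ over $\Q L$. A torsion-free group of rational cohomological dimension at most one is free \cite{Du}. So $L$ is free, which completes the proof of (2).
\end{proof}

\begin{cor}\label{rational}
Let $Y$ be a finite connected 2--complex, let $G=\pi_1(Y)$, and suppose that $H_2(Y;\Q[G/G^{(m)}_r])=0$ for some finite $m$. Then the covering of $Y$ corresponding to $G^{(\omega)}_r$ is rationally acyclic, and $G^{(n)}_r/G^{(\omega)}_r$ is free for all large $n$. Every finitely generated subgroup of $\G=G/G^{(\omega)}_r$ is finitely presented.
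\end{cor}

\begin{proof}[Proof of Corollary \ref{rational}]
The first two assertions are Theorem \ref{main} with $X$ a point. In particular $C_*=C_*(Y;\Q\G)$ is a free resolution of $\Q$ of length two. Its top differential remains injective over $D$, by the proof of Proposition \ref{split}.

For the last assertion we argue as in \cite{JL}. Let $L\subset\G$ be generated by $d$ elements, and let $P$ be its rational relation module, so that
\[
0\longrightarrow P\longrightarrow\Q L^d\longrightarrow\Q L\longrightarrow\Q\longrightarrow0
\]
is exact. The complex $C_*$ is also a free resolution over $\Q L$, so $P$ is projective. By Lemma \ref{expand}(2), $D(L)\otimes_{\Q L}C_*$ is a subcomplex of $D\otimes_{\Q\G}C_*$. Hence $H_2(L;D(L))=0$. This means that $D(L)\otimes_{\Q L}P$ embeds in $D(L)^d$, so it is finite-dimensional. Write $P$ as a summand of a free module with a fixed basis. Its span over $D(L)$ is finite-dimensional, so it involves only finitely many basis elements. Thus $P$ is a summand of a finitely generated free module, and is finitely generated.

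A theorem of Bieri and Strebel \cite[Theorem A]{BS} now applies. It says that if $L$ is finitely generated with finitely generated rational relation module, then for every epimorphism $\chi\colon L\to\Z$ the group $L$ is an HNN extension whose base and associated subgroups are finitely generated and lie in $\ker\chi$. In that situation $L$ is finitely presented if the base is.

Fix $n$ with $\G_n$ free. If $L\subset\G_n$ then $L$ is free of finite rank. Otherwise let $k<n$ be the largest index with $L\subset\G_k$, and let $\rho>0$ be the rank of the image of $L$ in $\G_k/\G_{k+1}$. Choose $\chi$ to factor through this image. The base of the resulting HNN extension either lies in $\G_{k+1}$, or has the same $k$ and a smaller $\rho$. The result follows by lexicographic induction on $(n-k,\rho)$.
\end{proof}

\begin{cor}\label{integral}
Let $Y$ be a finite connected 2--complex with $H_1(Y;\Z)$ torsion-free and $H_2(Y;\Z)=0$, and let $G=\pi_1(Y)$. Then $G^{(\omega)}$ is perfect, and for all sufficiently large $n$ there is a free group $F$ with $G^{(n)}=G^{(\omega)}\rtimes F$. Hence $G^{(n)}/G^{(n+\alpha)}\cong F/F^{(\alpha)}$ for every ordinal $\alpha$. The group $G/G^{(\omega)}$ has cohomological dimension at most $2$, and it and all its finitely generated subgroups are finitely presented.
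\end{cor}

\begin{proof}[Proof of Corollary \ref{integral}]
For $j\le\omega$ let $Y_j$ be the covering corresponding to $G^{(j)}_r$. The hypotheses give $H_2(Y;\F_p)=0$ for every prime $p$. By Lemma \ref{strebel}, $H_2(Y_j;\F_p)=0$ for finite $j$. The same holds for $j=\omega$, since a non-zero 2--cycle in $Y_\omega$ would remain non-zero in some $Y_j$. So $H_1(Y_j;\Z)$ is torsion-free for all $j\le\omega$. By induction, $G^{(j)}=G^{(j)}_r$ for all $j\le\omega$.

By Corollary \ref{rational}, $Y_\omega$ is rationally acyclic. Its integral homology is torsion-free, so it is acyclic. Hence $G^{(\omega)}$ is perfect, and the chain complex of $Y_\omega$ is a free resolution of length two for $G/G^{(\omega)}$. The remaining statements follow from Corollary \ref{rational}, since an epimorphism onto a free group splits.
\end{proof}

One consequence has no counterpart for the lower central series, where any set that generates $H_1$ generates every nilpotent quotient.

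\begin{cor}\label{onto}
Let $G$ be as in Corollary \ref{integral}, and let $g_1,\dots,g_d$ represent a basis of $H_1(G;\Z)$. If these elements generate $G/G^{(n)}$ for every finite $n$, then they freely generate $G/G^{(\omega)}$. In particular, an endomorphism of a finitely generated free group $F$ that is surjective modulo every $F^{(n)}$ is an automorphism.
\end{cor}

\begin{proof}[Proof of Corollary \ref{onto}]
Apply Theorem \ref{main}, with $m=0$, to the mapping cylinder of a map from a wedge of $d$ circles to $Y$ representing the $g_i$. By (3), $H$ is free on the $g_i$. Since $H\G_n=\G$, part (2) gives $\G_n=(H\cap\G_n)*F'$ with $F'$ free. Since $H\G_{n+1}=\G$, the factor $H\cap\G_n$ maps onto the abelianization of $\G_n$. So $F'$ is trivial, and $H=\G$.
\end{proof}

\begin{rem}\label{double}
Some hypothesis on $H_2$ is needed. Let $F$ be free of rank two, let $S$ be the kernel of an epimorphism from $F$ to the alternating group of degree five, and let $G=F*_SF$. We have $F=SF^{(n)}$ for all $n$, so the two copies of $F$ agree in every solvable quotient of $G$. Therefore $G^{(\omega)}$ is the kernel of the folding map $G\to F$. This kernel is non-trivial and acts freely on the Bass--Serre tree. So it is free, and is not perfect.
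\end{rem}

\begin{rem}\label{deep}
The integer $n$ in Corollary \ref{integral} can be arbitrarily large. Let $F$ be free on $x,y$, take $w\in F^{(j)}-F^{(j+1)}$, and let $G=\langle x,y,z\mid wzw^{-1}=z^2\rangle$. The relation reads $z=[w,z]$, so $z\in G^{(j+1)}$. Induce the $\langle w\rangle$--module $\Z[\frac12]$, on which $w$ acts by $2$, up to $F/F^{(j+1)}$. The resulting semidirect product is a solvable quotient of $G$ in which $z$ survives. So $z$ is a non-trivial element of $G^{(j+1)}/G^{(\omega)}$ with a $2^k$-th root for every $k$, and this group is not free.
\end{rem}

\section{Bounded cohomology and stable commutator length}\label{bounded}

In this section a \emph{$k$--cocycle} on a group $A$ is an alternating function $c\colon A^{k+1}\to\R$ that is invariant under left translation and has zero simplicial coboundary. Bounded cocycles, with the supremum norm, compute $H^k_b(A;\R)$ and its seminorm.

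We say that $\phi\colon A\to B$ \emph{preserves stable commutator length} if $\scl_B(\phi(z))=\scl_A(z)$ for every formal sum $z=g_1+\dots+g_l$ of elements of $A$ that is zero in $H_1(A;\Z)$. See \cite{Ca} for background.

\begin{thm}\label{extend}
Let $(Y,X)$ be a finite relative 2--complex with $H_2(Y,X;\Q)=0$. Put $A=\pi_1(X)$ and $B=\pi_1(Y)$, and suppose that $A^{(\omega)}_r=1$. Then, for $k\ge2$, every bounded $k$--cocycle on $A$ extends to a cocycle on $B$ of the same norm. Moreover $A\to B$ preserves stable commutator length.
\end{thm}

We need two lemmas. The sum over vertices in the first is the usual construction for free products; compare \cite{BBF}.

\begin{lem}\label{average}
Let $H$ be a subgroup of a group $\G$, and let $N$ be a normal subgroup of $\G$ with $\G/N$ amenable. Suppose that every finitely generated subgroup $L$ of $N$ acts on a tree with trivial edge stabilizers whose vertex set contains the $L$--set $\G/H$. Then, for $k\ge2$, every bounded $k$--cocycle $c$ on $H$ extends to a cocycle on $\G$ of the same norm.
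\end{lem}

\begin{proof}[Proof of Lemma \ref{average}]
Left translation carries $c$ to a well-defined function $c_v$ on $v^{k+1}$ for each coset $v\in\G/H$.

Fix $L$ and its tree. The group $L$ acts freely on the pairs $(v,e)$, where $v\in\G/H$ and $e$ is an edge at $v$. So we may choose elements $\xi(v,e)\in v$ equivariantly. Define $p_v\colon\G\to v$ as follows. If $x\in v$, put $p_v(x)=x$. Otherwise put $p_v(x)=\xi(v,e)$, where $e$ is the first edge of the path from $v$ to $xH$. Let
\[
c^L(x_0,\dots,x_k)=\sum_{v\in\G/H}c_v\bigl(p_v(x_0),\dots,p_v(x_k)\bigr).
\]
If $v$ is not the median of $x_0H$, $x_1H$ and $x_2H$, then two of these vertices lie in the same component of the complement of $v$. The corresponding term then vanishes, because $c$ is alternating. So at most one term is non-zero, and $\|c^L\|\le\|c\|$. The function $c^L$ is alternating and $L$--invariant, has zero coboundary, and restricts to $c_v$ on each coset $v$.

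The finitely generated subgroups of $N$ form a directed set. Let $c^N$ be a cluster point of the net $(c^L)$ for pointwise convergence. It has the same properties, and is $N$--invariant. Finally, define $\hat c(x_0,\dots,x_k)$ by applying a right-invariant mean on $\G/N$ to the function $g\mapsto c^N(gx_0,\dots,gx_k)$. Then $\hat c$ is a cocycle on $\G$ with $\|\hat c\|\le\|c\|$. If all $x_i$ lie in $H$, the function being averaged has the constant value $c(x_0,\dots,x_k)$.
\end{proof}

\begin{lem}\label{bavard}
Let $\phi\colon A\to B$ be a homomorphism such that $H^2(B;\R)\to H^2(A;\R)$ is injective. Suppose that every bounded 2--cocycle on $A$ is the pullback of a cocycle on $B$ of the same norm. Then $\phi$ preserves stable commutator length.
\end{lem}

\begin{proof}[Proof of Lemma \ref{bavard}]
The \emph{defect} of a function $q\colon A\to\R$ is $\sup|q(g)+q(h)-q(gh)|$. When it is finite, put $\bar q(g)=\lim q(g^n)/n$, and extend $\bar q$ linearly to formal sums. For $z=\sum g_i$ null-homologous, $4\scl_A(z)$ is the limit of $\frac1n$ times the $\ell^1$ filling norm of $\sum g_i^n$ in the bar complex \cite[Sections 2.5 and 2.6]{Ca}. By the Hahn--Banach theorem, this says that
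\[
4\scl_A(z)=\sup\{\bar q(z)\mid q\text{ has defect at most }1\}.
\]

Take such a $q$. Replacing $q(g)$ by $\frac12(q(g)-q(g^{-1}))$ does not change $\bar q$ and does not increase the defect. Then
\[
c(x_0,x_1,x_2)=q(x_0^{-1}x_1)+q(x_1^{-1}x_2)-q(x_0^{-1}x_2)
\]
is a cocycle of norm at most $1$. It is the pullback of a cocycle $\hat c$ on $B$ of norm at most $1$. The class of $\hat c$ in $H^2(B;\R)$ pulls back to zero, so it is zero. Thus $\hat c$ is the coboundary of a function $q'\colon B\to\R$ of defect at most $1$. The difference $q'\phi-q$ is a homomorphism, so it vanishes on $z$. Hence $\bar{q}'(\phi(z))=\bar q(z)$, and $\scl_B(\phi(z))\ge\scl_A(z)$. The reverse inequality holds for every homomorphism.
\end{proof}

\begin{proof}[Proof of Theorem \ref{extend}]
Use the notation of Theorem \ref{main}. By part (3), $A$ maps isomorphically onto $H$. The proof of part (2) supplies a tree for $N=\G_n$, and $\G/N$ is solvable. So Lemma \ref{average} extends the cocycle to $\G$, and we pull it back to $B$. Since $H^2(Y,X;\R)=0$, the composition $H^2(B;\R)\subset H^2(Y;\R)\to H^2(X;\R)$ is injective. It factors through $H^2(A;\R)$, so Lemma \ref{bavard} applies.
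\end{proof}

For the conjecture of Calegari and Walker we need the case $m>0$ of the main theorem.

\begin{cor}\label{ranktwo}
Every injective homomorphism from a free group of rank two to a free group preserves stable commutator length.
\end{cor}

\begin{proof}[Proof of Corollary \ref{ranktwo}]
Let $H=\langle a,b\rangle\subset F$ be the image. The inclusion of a free factor preserves stable commutator length, so we may assume that $F$ is finitely generated. Let $Y$ be the mapping cylinder of a map of wedges of circles realizing $H\subset F$, and let $X\subset Y$ be the wedge of two circles.

Choose $m$ with $[a,b]\in F^{(m)}-F^{(m+1)}$, and put $R=\Q[F/F^{(m)}]$. Then $H_2(Y,X;R)$ is the kernel of $H_1(X;R)\to H_1(Y;R)$. Both modules are torsion-free over the Ore domain $R$, since $X$ and $Y$ have the homotopy types of graphs. The first has rank one, because $H\not\subset F^{(m)}$. The map is non-zero, because a lift of $[a,b]$ has non-zero image in $H_1(Y;R)=H_1(F^{(m)};\Q)$. So it is injective, and Theorem \ref{main} applies with $\G=F$.

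As before, Lemma \ref{average} extends bounded 2--cocycles from $H$ to $F$. Since $H^2(F;\R)=0$, Lemma \ref{bavard} finishes the proof.
\end{proof}

\subsection{Groups of higher dimension}

If $B$ is merely finitely presented with $H_2(B;\Q)=0$, then 3--cells intervene and Proposition \ref{split} is not available. But the retraction $\pi$ still separates cosets, and that is enough for Lemma \ref{average}.

\begin{thm}\label{sclfree}
Let $F$ be free and let $B$ be finitely presented with $H_2(B;\Q)=0$. If $\phi\colon F\to B$ is injective on $H_1(-;\Q)$, then $\phi$ preserves stable commutator length.
\end{thm}

\begin{proof}[Proof of Theorem \ref{sclfree}]
We may assume $F\neq1$. After enlarging $F$ by a free factor, we may also assume that $\phi$ is an isomorphism on $H_1(-;\Q)$. Let $x_1,\dots,x_l$ be a basis of $F$. Put $\G=B/B^{(\omega)}_r$, with the residual series $\G_j=B^{(j)}_r/B^{(\omega)}_r$, and put $\K_j=\K(\G/\G_j)$.

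We use two results of Cochran and Harvey. First, $F/F^{(j)}$ embeds in a quotient of $B/B^{(j)}_r$ for every $j$ \cite[Theorem 4.1 and Proposition 2.4]{CH}. So we may regard $F$ as a subgroup of $\G$. Second, $H_1(F;\K_j)\to H_1(B;\K_j)$ is an isomorphism \cite[Proposition 4.3]{CH}. Dually, restriction is an isomorphism on $H^1(-;\K_j)$. For $j\ge1$ both groups have $H^0(-;\K_j)=0$. Hence every derivation $F\to\K_j$ extends uniquely to $B$.

\smallskip
\emph{Step 1: extending the Fox derivatives.} To extend the Fox derivative $\partial/\partial x_i$ to $B$ is to solve a finite linear system, with coefficients in the group ring, for its values on the generators of $B$. This system has a unique solution over each $\K_j$ with $j\geq 1$. So it has a unique solution over $\K$, and that solution lies in $D$. We obtain derivations $d_i\colon B\to D$. Every derivation $B\to\K_j$ vanishes on $B^{(j+1)}_r$, so each $d_i$ factors through $\G$. Moreover
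\begin{equation}\label{fox}
g-1=\sum_id_i(g)(x_i-1)\qquad(g\in\G),
\end{equation}
since the two sides are derivations that agree on $F$. Put $d=(d_1,\dots,d_l)$. The group $\G$ is finitely generated, so Proposition \ref{union} gives an $n$ with $d(\G)\subset(T^n)^l$. Put $N=\G_n$.

\smallskip
\emph{Step 2: separating cosets.} Let $\Omega=\G/F$ and let $E$ be the kernel of $\Q\Omega\to\Q$. With $\pi$ as in Proposition \ref{retraction}, define
\[
\theta(gF)=d(g)-\pi(d(g))\in(T^n)^l .
\]
This is well defined, since $d(gf)-d(g)=g\,d(f)\in\Q\G^l$ for $f\in F$. Extend $\theta$ linearly to $\Q\Omega$. Its restriction to $E$ is $\Q N$--linear, because $d(hg)-d(hg')=h(d(g)-d(g'))$ and $\pi$ is $\Q N$--linear.

Suppose $\theta(gF)=\theta(g'F)$. Then $d(g)-d(g')\in\Q\G^l$. By \eqref{fox}, $g-g'$ lies in the left ideal of $\Q\G$ generated by the $x_i-1$. This ideal is the kernel of $\Q\G\to\Q\Omega$, so $gF=g'F$. Together with Lemma \ref{expand}(1), this proves:
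\begin{itemize}
\item[$(**)$] for distinct $u,v\in\Omega$ there is a $\Q N$--linear map $\lambda\colon E\to\Q N$ with $\lambda(u-v)\neq0$.
\end{itemize}

\smallskip
\emph{Step 3: the trees.} Let $L\subset N$ be finitely generated, and write $L_u$ for the stabilizer of $u\in\Omega$. Consider decompositions
\[
L=L_1*\dots*L_p*F'
\]
in which $F'$ is free of rank $q$, the $L_i$ are non-trivial, and every non-trivial $L_u$ is conjugate into some $L_i$. By Grushko's theorem there is such a decomposition with $p+2q$ maximal. Its Bass--Serre tree has trivial edge stabilizers, so each non-trivial $L_u$ fixes exactly one vertex.

We claim that distinct $u,v\in\Omega$ with non-trivial stabilizers determine distinct vertices. If not, we may translate so that $L_u$ and $L_v$ both lie in one factor, say $L_1$. The module $\Q N$ is free over $\Q L_1$. So $(**)$ and Lemma \ref{tree} give an $L_1$--tree with trivial edge stabilizers, and an equivariant map from $\Omega$ to its vertices that separates $u$ and $v$. Every stabilizer $L_w$ contained in $L_1$ fixes a vertex of this tree. The group $L_1$ fixes no vertex, since the unique fixed vertices of $L_u$ and $L_v$ differ. Substituting the resulting decomposition of $L_1$ increases $p+2q$. This contradiction proves the claim.

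Thus the points of $\Omega$ with non-trivial stabilizer embed equivariantly in the vertex set of the Bass--Serre tree. The other points form free orbits, and we attach them equivariantly as new leaves.

The hypothesis of Lemma \ref{average} now holds for $F\subset\G$. So every bounded 2--cocycle on $F$ extends to $\G$, and hence to $B$, with the same norm. Since $H^2(B;\R)=0$, Lemma \ref{bavard} completes the proof.
\end{proof}

\begin{rem}
Our arguments give no information about the inside of the perfect group $G^{(\omega)}$. This is why Theorem \ref{volume} assumes residual solvability, and we do not answer Gordon's question for an arbitrary knot $K$. We also do not know whether the finitely presented group $G/G^{(\omega)}$ of Theorem \ref{knots} is always the group of a knot in a homology sphere.
\end{rem}

\end{document}
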